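\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}\ }
\newcommand{\done}{\hfill\rule{5pt}{9pt}\medskip}

\begin{document}

\title{A Mhaskar--Rakhmanov--Saff-type theory for homogeneous and
weighted polynomials in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the real line, weighted polynomials with a convex external field are
described by the explicit formulas of Mhaskar, Rakhmanov and Saff. The same
potential theory describes homogeneous polynomials on convex curves. In
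several variables the corresponding problem is a nonlinear Monge--Amp\`ere
equation, which has been solved only in special cases. We solve it in every
dimension, with no smoothness assumptions, for 1) homogeneous polynomials on
an arbitrary centrally symmetric convex body, 2) weighted polynomials with an
arbitrary convex external field. In both cases the extremal function is
obtained from integrals over ellipses. For convex bodies and for finite
fields we also find the density and the support of the equilibrium measure.
As an application, homogeneous polynomials extend from a finite dimensional
subspace to any real normed space with a loss in norm that is subexponential
in the degree.
\end{abstract}

\footnotetext[1]{AMS classification: Primary 32U35, 41A10, Secondary 31A15,
32W20, 52A20.}
\footnotetext[2]{Key words and phrases: homogeneous polynomials, weighted
polynomials, convex body, extremal function, equilibrium measure}

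\section{Introduction}

The theory of weighted polynomials $e^{-nQ}P_n$, $\deg P_n\le n$, on the real
line rests on the explicit solution of one extremal problem. By the work of
Mhaskar and Saff \cite{MS} and Rakhmanov \cite{R}, if $Q$ is convex then these
polynomials live on an interval whose endpoints solve two integral equations.
The equilibrium measure on this interval, and the largest possible growth of
the polynomials away from it, are given by explicit integrals; see
\cite[Chapter IV]{ST}.

Homogeneous polynomials of two variables are weighted polynomials of one
variable. Benko and Kro\'o \cite{BK}, and independently Varj\'u \cite{V}, used
this to prove the planar case of Kro\'o's conjecture, that every continuous
function on a centrally symmetric convex surface is a uniform limit of sums of
two homogeneous polynomials. The core of the argument in \cite{BK} is the
determination of the support and the density of an equilibrium measure. No
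such information was available in higher dimensions, and the results obtained
there came from direct constructions. This includes the recent proof of the
full conjecture by Colbrook \cite{C}.

The questions which the planar method answers along the way have thus remained
open. How large can a homogeneous polynomial be if it is bounded on a convex
body? Where does a weighted polynomial of several variables live? What is the
equilibrium density? These questions concern two extremal functions. Let
$H_n^d$ be the space of homogeneous polynomials of degree $n$ in $d$
variables, and let $\|\cdot\|_E$ be the uniform norm on $E$. For a compact set
$E\subset\C^d$ and a function $Q$ on $\R^d$ put
\begin{align*}
\Psi_E(z)&:=\sup\{|h(z)|^{1/n}:\ n\ge1,\ h\in H^d_n,\ \|h\|_E\le1\},\\
V_Q(z)&:=\sup\{\tfrac1n\log|P(z)|:\ n\ge 1,\ \deg P\le n,\
|P|\le e^{nQ}\text{ on }\R^d\}.
\end{align*}
We allow complex coefficients. For real sets this makes no difference, as one
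sees by taking high powers.

The general theory of these functions is well developed
(\cite[Appendix B]{ST}, \cite{BB}), but few of them are known. For the unit
ball $K$ of a real norm, $\Psi_K$ was computed by Siciak and Dru\.zkowski when
the norm is Euclidean, and by Baran \cite{B99} when $d=2$; see the account in
\cite{BS}. The weighted form of the Euclidean case, with its equilibrium
measure, is the subject of \cite{BLMP}. In the unweighted case, where $Q=0$ on
a convex body and $Q=+\infty$ outside, $V_Q$ was found by Lundin \cite{Lu} and
Baran \cite{B92} for symmetric bodies and by Burns, Levenberg and Ma`u
\cite{BLM} in general. The corresponding measures were computed in
\cite{BT,BLMR}. For general weights on open subsets of $\C^d$ there are
formulas involving an infimum over all analytic discs \cite{MSi}.

In this paper we compute $\Psi_K$ for every centrally symmetric convex body
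(Theorem \ref{t1}) and $V_Q$ for every convex field (Theorem \ref{t2}). We
then find the equilibrium measures and their supports (Theorems \ref{t3} and
\ref{t4}).

The upper estimates in Theorems \ref{t1} and \ref{t2} are one-dimensional and
classical. The new point is that they are sharp, which comes down to the
plurisubharmonicity of the resulting bounds. For Theorem \ref{t1} we prove
this by an inequality of Wirtinger type. That inequality involves only three
real vectors at a time, and it can also be derived from the theorem of Kalton,
Koldobsky, Yaskin and Yaskina \cite{KKYY} that every three-dimensional normed
space embeds in $L_0$; such an embedding need not exist for $d\ge4$. For
Theorem \ref{t2} we combine convex duality with Kiselman's minimum principle
\cite{Ki}. The use of ellipses goes back to \cite{Lu,BLM}, and that of a dual
holomorphic map to Lempert \cite{Le}. Reading off the equilibrium density from
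the normal derivative of the extremal function is the idea of \cite{BT,BLMR}.

\section{Main Results}

We write $z=x+iy$ with $x,y\in\R^d$ and $a\cdot b=\sum a_jb_j$, and we
abbreviate ``plurisubharmonic'' to ``psh''. Central symmetry is always with
respect to the origin. The Minkowski functional of $K$ is denoted by
$|\cdot|_K$.

\begin{theorem}\label{t1}
For every centrally symmetric convex body $K\subset\R^d$ and all
$x,y\in\R^d$,
\begin{equation}\label{e1}
\Psi_K(x+iy)=2\exp\Big(\frac1{2\pi}\int_0^{2\pi}
\log|x\cos\theta+y\sin\theta|_K\,d\theta\Big).
\end{equation}
\end{theorem}

In particular, $\Psi_K(x+iy)$ depends only on the section of $K$ by the span
of $x$ and $y$. This leads to a Hahn--Banach theorem for polynomials. Below,
$\|h\|$ is the supremum of $|h|$ on the unit ball.

\begin{corollary}\label{c1}
Let $Y$ be a finite dimensional real normed space and let $\epsilon>0$. There
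is a constant $C=C(Y,\epsilon)$ with the following property. For every real
normed space $X\supset Y$ and every $n$, each real homogeneous polynomial $h$
of degree $n$ on $Y$ extends to a homogeneous polynomial $\tilde h$ on $X$
with $\|\tilde h\|\le C(1+\epsilon)^n\|h\|$.
\end{corollary}

For comparison, composing $h$ with a projection $\Pi$ onto $Y$ gives only the
factor $\|\Pi\|^n$.

By a {\it convex field} we mean a lower semicontinuous convex function
$Q:\R^d\to(-\infty,+\infty]$, $Q\not\equiv+\infty$, which tends to $+\infty$
at infinity. Such a function satisfies
\begin{equation}\label{e2}
Q(x)\ge\alpha|x|-\beta\qquad\text{for some }\alpha>0,\ \beta\in\R.
\end{equation}
By an {\it ellipse} we mean a map $f(\zeta)=a+c\zeta+\bar c/\zeta$ with
$a\in\R^d$, $c\in\C^d$. It takes the unit circle $\T$ onto a real ellipse, a
segment or a point. The Poisson integral of a function $g$ on $\T$ is denoted
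by $\PP[g]$.

\begin{theorem}\label{t2}
For every convex field $Q$ and every $z\in\C^d$,
\begin{equation}\label{e3}
V_Q(z)=\inf\Big\{\log\frac1{|\zeta|}+\PP[Q\circ f](\zeta):\
f\text{ an ellipse},\ 0<|\zeta|<1,\ f(\zeta)=z\Big\}.
\end{equation}
Suppose in addition that $Q\in C^1(\R^d)$. If an ellipse $f$ satisfies
\begin{equation}\label{e4}
\int_{-\pi}^{\pi}\nabla Q(f(e^{i\phi}))\,d\phi=0,\qquad
\frac1{2\pi}\int_{-\pi}^{\pi}\nabla Q(f(e^{i\phi}))\cdot f(e^{i\phi})\,d\phi=1,
\end{equation}
then $V_Q(f(\zeta))=\log(1/|\zeta|)+\PP[Q\circ f](\zeta)$ for all
$0<|\zeta|<1$. The points $f(\zeta)$ obtained in this way cover the complement
in $\C^d$ of the set $\{x\in\R^d:V_Q(x)=Q(x)\}$.
\end{theorem}

For $d=1$ the equations (\ref{e4}) are the classical equations for the
endpoints of the support. In the unweighted case (\ref{e3}) is the theorem of
Burns, Levenberg and Ma`u.

Now let $Q$ be a finite convex field. Its equilibrium measure is
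$\mu_Q:=(dd^cV_Q)^d$, where $dd^c=\frac i\pi\partial\bar\partial$. This
probability measure is the limit distribution of the weighted Fekete points
\cite{BBW}. With $\omega=1-\cos\phi$, define
\begin{align*}
I_x(v,y)&:=\frac1{2\pi}\int_0^\pi
\frac{Q(x+\omega v+y\sin\phi)+Q(x+\omega v-y\sin\phi)-2Q(x)}{\omega}\,d\phi,\\
\HH(x,\xi)&:=\sup_{v,y\in\R^d}\{\xi\cdot y-I_x(v,y)\},\\
M(x)&:=\HH(x,0)=\sup_{v\in\R^d}\ \frac1\pi\int_0^\pi
\frac{Q(x)-Q(x+\omega v)}{\omega}\,d\phi.
\end{align*}
The last equality holds because $I_x(v,y)\ge I_x(v,0)$ by convexity.

\begin{theorem}\label{t3}
Let $Q$ be a finite convex field. Then $M$ is continuous,
$$\{x\in\R^d:V_Q(x)=Q(x)\}=\{M\le1\},\qquad
\supp\mu_Q=\overline{\{M<1\}},$$
and
\begin{equation}\label{e5}
d\mu_Q(x)=\frac{d!}{(2\pi)^d}\,\vol\{\xi\in\R^d:\HH(x,\xi)\le1\}\,dx.
\end{equation}
If $Q$ is even, then $\supp\mu_Q=\{M\le 1\}$ and
\begin{equation}\label{e6}
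M(x)=\frac2\pi\int_0^1\frac{t}{\sqrt{1-t^2}}\,\frac{d}{dt}Q(tx)\,dt .
\end{equation}
\end{theorem}

Thus every weighted polynomial attains its norm on $\{M\le1\}$, and a bounded
sequence $e^{-nQ}P_n$ is exponentially small outside this set. A point belongs
to $\{M\le 1\}$ exactly when, on each line through it, it lies in the
Mhaskar--Rakhmanov--Saff interval of the restriction of $Q$.

For $Q(x)=|x|^2$ one finds $\HH=|x|^2+|\xi|^2/4$, so the density is a multiple
of $(1-|x|^2)_+^{d/2}$. In contrast with the case $d=1$, the support need not
be convex. Indeed, for $Q(x)=\frac\pi2\max\{1+|x_1|,|x_2|\}$ formula
(\ref{e6}) gives $M(\pm1,2)=1$ and $M(0,2)=\sqrt3$.

Finally we return to a convex body $K\subset\R^{m+1}$, $m\ge1$. As in
\cite{BK}, homogeneous polynomials on the boundary of $K$ correspond to
weighted polynomials on $\R^m$ with the field $Q(x)=\log|(1,x)|_K$, which is
not convex. Here $V_Q(z)=\log\Psi_K(1,z)$, and we write
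$\mu_K:=(dd^cV_Q)^m$.

\begin{theorem}\label{t4}
Let $K\subset\R^{m+1}$ be a centrally symmetric convex body and let
$Q(x)=\log|(1,x)|_K$. For almost every $x\in\R^m$,
$$\delta_x(y):=\frac1\pi\int_0^\infty\frac{Q(x+ty)+Q(x-ty)-2Q(x)}{t^2}\,dt$$
is a norm on $\R^m$, and
$$d\mu_K(x)=\frac{m!}{(2\pi)^m}\,
\vol\{\xi\in\R^m:\ \xi\cdot y\le\delta_x(y)\text{ for all }y\}\,dx.$$
In particular, $\supp\mu_K=\R^m$.
\end{theorem}

\section{Proof of Theorem \ref{t1}}

We need two lemmas. The first, due to Siciak, turns psh functions into
polynomials; we include its short proof. The second is the main step.

\begin{lemma}\label{l1}
Let $E\subset\C^d$ be compact. Let $u$ be psh on $\C^d$, with
$u(\lambda z)=u(z)+\log|\lambda|$ for $\lambda\in\C$ and $u\le0$ on $E$. Then
$u\le\log\Psi_E$.
\end{lemma}

\begin{lemma}\label{l2}
For every norm $N$ on $\R^d$ the function
$$u(z):=\log2+\frac1{2\pi}\int_0^{2\pi}\log N(\re(e^{-i\theta}z))\,d\theta$$
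is psh on $\C^d$.
\end{lemma}

\pf{Lemma \ref{l1}}
By homogeneity it suffices to show that $\Psi_E(z)\le1$ implies $u(z)\le0$.
Let $F:=\{\lambda w:|\lambda|=1,\ w\in E\}$. The homogeneous parts $p_j$ of a
polynomial $p$ satisfy $|p_j(z)|\le\|p_j\|_E\le\|p\|_F$. Hence
$|p(z)|\le(1+\deg p)\|p\|_F$. Applying this to the powers of $p$, we see that
$z$ lies in the polynomial hull of $F$. This hull coincides with the hull with
respect to psh functions on $\C^d$ \cite[Theorem 4.3.4]{H}. Since $u\le 0$ on
$F$, we get $u(z)\le0$.
\done

\pf{Lemma \ref{l2}}
The function $u$ is continuous with values in $[-\infty,\infty)$. This follows
from $N(\re(e^{-i\theta}z))\ge c\max_j|\re(e^{-i\theta}z_j)|$ and the uniform
integrability of the translates of $\log|\cos\theta|$. We may assume that
$d\ge4$, since $N$ can be extended to a larger space. By approximation we may
also assume that $N$ is $C^\infty$ away from $0$ and that $D^2N(p)[w,w]>0$
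whenever $p$ and $w$ are linearly independent.

Let $z=x+iy$ with $x,y$ linearly independent. Then $u$ is smooth near $z$. Put
$$\gamma(\theta):=x\cos\theta+y\sin\theta,\qquad
G(\theta):=(\nabla\log N)(\gamma(\theta)),\qquad
B(\theta):=(D^2\log N)(\gamma(\theta)),$$
and $A:=\frac1{2\pi}\int_0^{2\pi}B\,d\theta$. For $w_1,w_2\in\R^d$ the
Laplacian of $\tau\mapsto u(z+\tau(w_1+iw_2))$ at $\tau=0$ equals
$A[w_1,w_1]+A[w_2,w_2]$. We shall show that $A[w,w]\ge0$ for every
$w\in\R^d$.

Homogeneity and the chain rule give $G\cdot\gamma=1$, $B\gamma=-G$ and
$B\gamma'=G'$. Since $x=\gamma\cos\theta-\gamma'\sin\theta$ and
$y=\gamma\sin\theta+\gamma'\cos\theta$, it follows that
\begin{equation}\label{e7}
Bx=-(G\sin\theta)',\qquad By=(G\cos\theta)'.
\end{equation}
Hence $Ax=Ay=0$. Moreover $B=D^2N(\gamma)/N(\gamma)-G\otimes G$, so
\begin{equation}\label{e8}
B[\psi,\psi]\ge0\qquad\text{whenever }G\cdot\psi=0,
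\end{equation}
with strict inequality if $\psi\ne0$.

Consider $g(\theta):=G(\theta)\cdot x$. It vanishes exactly when the tangent
to the unit circle of $N$ in the plane of $x,y$, at the point
$\gamma/N(\gamma)$, is parallel to $x$. So it has just two zeros $\theta_0$
and $\theta_0+\pi$ in a period. They are simple. Indeed, at such a zero
$\gamma'=ax+b\gamma$ with $a\neq0$, and $B[\gamma,x]=-g=0$, so that
$g'=B[\gamma',x]=aB[x,x]\ne0$.

Subtracting a multiple of $\gamma(\theta_0)$ from $w$ does not change
$A[w,w]$. We may therefore assume that $G(\theta_0)\cdot w=0$. As $N$ is even,
$G(\theta_0+\pi)\cdot w=0$ as well. Consequently $\lambda:=(G\cdot w)/g$ is a
smooth periodic function. Let $k:=-g\sin\theta$. By (\ref{e7}) we have
$B[x,x]=k'$ and $B[w,x]=(\lambda k)'$. Now (\ref{e8}) with
$\psi=w-\lambda x$ yields
$$B[w,w]\ge2\lambda(\lambda k)'-\lambda^2k'=(\lambda^2k)'.$$
Integration over a period gives $A[w,w]\ge0$.

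Thus $u$ is psh outside the closed set
$\Sigma:=\{e^{i\theta}p:\theta\in\R,\ p\in\R^d\}$. For fixed $w\in\C^d$ the
set $\Sigma+\C w$ is a smooth image of $\R^{d+3}$. It has measure zero in
$\C^d$, because $d+3<2d$. So for almost every $z$ the line $z+\C w$ misses
$\Sigma$, and $u(z)\le\frac1{2\pi}\int_0^{2\pi} u(z+e^{it}w)\,dt$. By
continuity and Fatou's lemma this inequality holds for every $z$.
\done

\pf{Theorem \ref{t1}}
Let $u$ be the function of Lemma \ref{l2} for $N=|\cdot|_K$. We have to show
that $\log\Psi_K=u$. Let $h\in H_n^d$ and $\|h\|_K\le1$. Since
$x\cos\theta+y\sin\theta=(e^{-i\theta}z+e^{i\theta}\bar z)/2$, the function
$e^{in\theta}h(x\cos\theta+y\sin\theta)$ is a polynomial in $e^{i\theta}$ with
constant term $2^{-n}h(z)$. Its modulus is at most
$|x\cos\theta+y\sin\theta|_K^n$. Jensen's inequality gives
$\log|h(z)|\le nu(z)$, so $\log\Psi_K\le u$.

On the other hand, $u(\lambda z)=u(z)+\log|\lambda|$, and $u(x)=\log|x|_K$ for
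real $x$. Lemmas \ref{l1} and \ref{l2} give $u\le\log\Psi_K$.
\done

\pf{Corollary \ref{c1}}
Fix $0<r<1$ with $r^{-2}\le1+\epsilon$. Choose functionals
$\ell_1,\dots,\ell_m$ of norm at most $1$ on $Y$ such that
$\max_j|\ell_j(y)|\ge r\|y\|$. Their norm preserving extensions define a map
$T:X\to\R^m$ which takes the unit ball into $K:=[-1,1]^m$. The polynomial
$h_1:=h\circ(T|_Y)^{-1}$ on $Z:=T(Y)$ satisfies
$\|h_1\|_{K\cap Z}\le r^{-n}\|h\|$.

The domain $\Omega:=\{\Psi_K<1\}$ is pseudoconvex. Let $Z_\C:=Z+iZ$. By Theorem
\ref{t1}, $\Omega\cap Z_\C=\{\Psi_{K\cap Z}<1\}$, so $|h_1|\le r^{-n}\|h\|$ on
this set. By Cartan's extension theorem the restriction map
$\mathcal O(\Omega)\to\mathcal O(\Omega\cap Z_\C)$ is onto. It is therefore an
open map of Fr\'echet spaces. Hence $h_1$ has a holomorphic extension $F$ with
$|F|\le Cr^{-n}\|h\|$ on the compact set $\{\Psi_K\le r\}$, where $C$ depends
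only on $m,Z,r$. This set is circled and contains $rK$. So the homogeneous
part $F_n$ of degree $n$ of $F$ extends $h_1$ and satisfies
$\|F_n\|_K\le Cr^{-2n}\|h\|$. Take $\tilde h:=(\re F_n)\circ T$.
\done

\section{Proof of Theorem \ref{t2}}

Denote the right hand side of (\ref{e3}) by $W(z)$. For $0<|\zeta|<1$ put
$$R(z,\zeta):=\inf\{\PP[Q\circ f](\zeta):\ f\text{ an ellipse},\
f(\zeta)=z\}.$$
A rotation shows that $R$ depends only on $z$ and $|\zeta|$. Thus
$$W(z)=\inf_{s>0}U(z,s),\qquad\text{where }\ U(z,s):=s+R(z,e^{-s}).$$
Let $\omega_s(\phi):=\cosh s-\cos\phi$. The Poisson kernel at $e^{-s}$ is
$\sinh s/\omega_s$, and the ellipses with $f(e^{-s})=x+iy$ are given by
\begin{equation}\label{e9}
f(e^{i\phi})=x+\omega_s(\phi)v+\frac{\sin\phi}{\sinh s}\,y,\qquad v\in\R^d.
\end{equation}

For a bounded measurable function $g$ on $\T$, with values in $\R$ or $\R^d$,
let $\hat g$ be the holomorphic function in the unit disc with
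$\re\hat g=\PP[g]$ and $\hat g(0)$ real. It belongs to the Hardy space $H^2$.
Let $Q^*(\xi):=\sup_x\{\xi\cdot x-Q(x)\}$. Denote by $\mathcal G$ the class of
bounded measurable $g:\T\to\R^d$ with mean value zero for which $Q^*\circ g$
is bounded. For $g\in\mathcal G$ set
$$L_g(z,\zeta):=\re(\hat g(\zeta)\cdot z)-\PP[Q^*\circ g](\zeta).$$
These functions are pluriharmonic in $(z,\zeta)$. The first of the following
three lemmas is the main one.

\begin{lemma}\label{l3}
If $Q$ is finite, then $R(z,\zeta)=\max_{g\in\mathcal G}L_g(z,\zeta)$.
Consequently $R$ is continuous and psh on $\C^d\times\{0<|\zeta|<1\}$.
\end{lemma}

\begin{lemma}\label{l4}
If $Q$ is finite, then $W$ is psh and $W(z)\le\log(1+|z|)+C$. Moreover,
$U(z,s)-s$ is a convex non-increasing function of $s$.
\end{lemma}

\begin{lemma}\label{l5}
If finite convex fields $Q_j$ increase to a convex field $Q$, then the
corresponding functions $W_j$ increase to $W$. If $Q$ is finite, then the
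infimum defining $W(z)$ is attained, except possibly when $z$ is real and
$W(z)=Q(z)$.
\end{lemma}

\pf{Lemma \ref{l3}}
Let $g\in\mathcal G$ and let $f$ be an ellipse. Since $\hat g(0)=0$, the
function $\hat g\cdot f$ has no pole at $0$ and belongs to $H^2$. Since $f$ is
real on $\T$, the real part of $\hat g\cdot f$ on $\T$ is $g\cdot f$. Hence
$\PP[g\cdot f]=\re(\hat g\cdot f)$. The inequality
$Q(f)\ge g\cdot f-Q^*(g)$ now gives
\begin{equation}\label{e10}
\PP[Q\circ f](\zeta)\ge L_g(f(\zeta),\zeta),
\end{equation}
with equality if $g\in\partial Q(f)$ almost everywhere on $\T$. In particular
$R\ge L_g$.

To find $g$ for which equality holds, we may assume that $\zeta=e^{-s}$. For
the ellipses (\ref{e9}), $\PP[Q\circ f](\zeta)$ is a finite convex function of
$v$. By Jensen's inequality it is at least $Q(x+v\sinh s)$, so it attains its
minimum. The subdifferential of an integral of convex functions is the
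integral of their subdifferentials \cite[Theorem 2.7.2]{Cl}. So for a
minimizing $f$ there is a measurable $g\in\partial Q(f)$ with
$$\int_{-\pi}^\pi\omega_s\,g\,\frac{\sinh s}{\omega_s}\,d\phi=0.$$
This says that $g$ has mean value zero. Both $g$ and
$Q^*\circ g=g\cdot f-Q\circ f$ are bounded. Thus $g\in\mathcal G$ and
$R(z,\zeta)=L_g(z,\zeta)$.

By (\ref{e9}), $R$ is an infimum of continuous functions. We have just seen
that it is also a supremum of pluriharmonic functions. Hence it is continuous
and psh.
\done

\pf{Lemma \ref{l4}}
By Lemma \ref{l3} the function $U(z,\re\tau)=\re\tau+R(z,e^{-\tau})$ is psh on
$\C^d\times\{\re\tau>0\}$. It does not depend on $\operatorname{Im}\tau$, so
it is convex in $s=\re\tau$. Kiselman's minimum principle \cite{Ki} states
that the infimum over $\tau$ of such a function is psh in $z$, or identically
$-\infty$. As $W\ge\min Q$, the function $W$ is psh.

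If $\sinh s\ge|z|$, then the choice $v=-x/\cosh s$ in (\ref{e9}) gives
$|f|\le1$ on $\T$. For such $s$ we therefore have
$U(z,s)-s\le\max_{|p|\le1}Q(p)$. This proves the growth estimate. It also
shows that the convex function $U(z,s)-s$ is bounded above as $s\to\infty$,
and so it is non-increasing.
\done

\pf{Lemma \ref{l5}}
Note first that $W\le Q$ on $\R^d$: take $v=0$ in (\ref{e9}) and let $s\to0$.
Let $\lambda:=\sup_jW_j(z)$. We must show that $W(z)\le\lambda$, and we may
assume that $\lambda<\infty$. Choose $s_j,v_j$ such that the ellipses $f_j$
given by (\ref{e9}) satisfy
$$s_j+\PP[Q_j\circ f_j](e^{-s_j})\le\lambda+1/j.$$
By (\ref{e2}) for $Q_1$, the numbers $s_j$ and $\PP[|f_j-x|](e^{-s_j})$ are
bounded. Pairing $\phi$ with $-\phi$, we deduce that
$$|v_j|\sinh s_j\qquad\text{and}\qquad
|y|\int_{-\pi}^\pi\frac{|\sin\phi|}{\omega_{s_j}(\phi)}\,d\phi$$
are bounded. Pass to a subsequence along which $s_j\to s$.

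If $s>0$, we may assume that $v_j\to v$. The limiting ellipse satisfies
$s+\PP[Q_k\circ f](e^{-s})\le\lambda$ for every $k$. By monotone convergence
the same holds with $Q$ in place of $Q_k$, so $W(z)\le\lambda$.

If $s=0$, then $y=0$ and $v_j=O(1/s_j)$. On the arc $|\phi|\le s_j^{2/3}$ we
have $f_j-x=O(s_j^{1/3})$, and the harmonic measure of this arc at $e^{-s_j}$
tends to $1$. Since $Q_k$ is continuous and bounded below, we get
$Q_k(x)\le\lambda$ for every $k$. Thus $W(x)\le Q(x)\le\lambda$.

The second assertion follows from the same argument with $Q_j=Q$.
\done

\pf{Theorem \ref{t2}}
Suppose that $\deg P\le n$ and $|P|\le e^{nQ}$ on $\R^d$. For an ellipse $f$
the function $\zeta^nP(f(\zeta))$ is a polynomial, so
$$\log|P(f(\zeta))|+n\log|\zeta|\le n\PP[Q\circ f](\zeta).$$
Hence $V_Q\le W$.

Let $Q$ be finite. By Lemma \ref{l4}, the function
$u(t,tz):=\log|t|+W(z)$, $t\ne0$, is psh and locally bounded above near
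$t=0$. It therefore extends to a psh function on $\C^{d+1}$ with
$u(\lambda\,\cdot)=u+\log|\lambda|$. The set
$$E:=\{e^{-Q(x)}(1,x):x\in\R^d\}\cup\{0\}$$
is compact by (\ref{e2}), and $u\le0$ on $E$ because $W\le Q$ on $\R^d$.
Lemma \ref{l1} gives $W(z)\le\log\Psi_E(1,z)=V_Q(z)$.

For a general convex field put $Q_j(x):=\min_p\{Q(p)+j|x-p|\}$,
$j\ge\alpha$. These are finite convex fields which increase to $Q$. We have
$W_j=V_{Q_j}\le V_Q$, and Lemma \ref{l5} gives $W\le V_Q$. This proves
(\ref{e3}).

Now let $Q\in C^1$. Let $f$ be an ellipse for which $g:=\nabla Q\circ f$ has
mean value zero on $\T$. Put $q:=Q\circ f$, and let $\kappa$ be the mean value
of $g\cdot f$. The function
$$k(\zeta):=\zeta\hat q'(\zeta)-\zeta\,\hat g(\zeta)\cdot f'(\zeta)$$
belongs to $H^2$. On $\T$ we have
$\re(ik)=dq/d\phi-g\cdot df/d\phi=0$. So $k$ is a real constant, and
$k=\re k(0)=\re(\hat g'(0)\cdot\bar c)=\kappa$.

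Fix $0<\zeta_0<1$ and let $z=f(\zeta_0)$. By the case of equality in
(\ref{e10}),
$$L_g(z,\zeta)=\re\big(\hat q(\zeta)+\hat g(\zeta)\cdot(z-f(\zeta))\big).$$
Hence $s+L_g(z,e^{-s})$ is a smooth minorant of $U(z,s)$ which touches it at
$s_0=-\log\zeta_0$. Its derivative at $s_0$ is $1-k(\zeta_0)=1-\kappa$.

If (\ref{e4}) holds, then this derivative is zero. By convexity $U(z,\cdot)$
has its minimum at $s_0$, which gives the stated value of $V_Q(f(\zeta_0))$.
Other values of $\zeta_0$ are handled by a rotation.

Conversely, let $z\notin\{x\in\R^d:V_Q(x)=Q(x)\}$. By Lemma \ref{l5} the
infimum in (\ref{e3}) is attained at some $s_0$ and $v$. The corresponding
ellipse satisfies the first equation in (\ref{e4}), as in the proof of Lemma
\ref{l3}. Keeping $v$ fixed in (\ref{e9}) and varying $s$, we obtain a $C^1$
majorant of $U(z,s)$ which touches it at $s_0$ and has a minimum there. The
minorant above must have the same derivative at $s_0$. Hence $\kappa=1$.
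\done

\section{Proof of Theorems \ref{t3} and \ref{t4}}

We treat the two theorems together, writing $m=d$ in the case of Theorem
\ref{t3}. In both cases $Q$ is locally Lipschitz on $\R^m$. The function
$V:=V_Q$ is psh, and it is continuous because it is also a supremum of
continuous functions. Moreover, $V(z)-\log(1+|z|)$ is bounded. It is a
standard property of weighted extremal functions
(\cite[Appendix B]{ST}, \cite{BB}) that $\mu:=(dd^cV)^m$ is a probability
measure carried by
$$S:=\{x\in\R^m:V(x)=Q(x)\}.$$

We use two more standard facts \cite[Chapter 3]{Kl}. The measure $(dd^cu)^m$
depends weakly continuously on $u$ under locally uniform convergence of
continuous psh functions. By the Chern--Levine--Nirenberg inequality, its mass
on a ball is at most $C_m$ times the $m$-th power of the oscillation of $u$ on
the concentric ball of twice the radius.

For a function $F$ on $\R^m$ let
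$$\Delta_pF(x):=F(x+p)+F(x-p)-2F(x),\qquad
T_F(x):=\int_0^1\max_{|p|\le t}\Delta_pF(x)\,\frac{dt}{t^2}.$$

\begin{lemma}\label{l6}
If $F$ is finite and convex, then $T_F\in L^r_{\rm loc}(\R^m)$ for every
$r<\infty$.
\end{lemma}

\begin{lemma}\label{l7}
{\rm(i)} Suppose that there is a finite convex function $F$ such that, for $x$
in any given compact subset of $\R^m$,
\begin{equation}\label{e11}
V(z)\le Q(x)+C\epsilon(1+T_F(x))\qquad\text{whenever }|z-x|\le\epsilon\le1.
\end{equation}
Then $\mu$ is absolutely continuous with respect to Lebesgue measure on
$\R^m$.

{\rm(ii)} Suppose that at a point $x\in\R^m$
\begin{equation}\label{e12}
\frac{V(x+\epsilon(u+iy))-V(x)}\epsilon\to p\cdot u+\delta(y),\qquad
\epsilon\to0^+,
\end{equation}
locally uniformly in $u,y\in\R^m$, where $p\in\R^m$. Then $\delta$ is convex
and positively homogeneous, and the density of $\mu$ at $x$ is
$$\frac{m!}{(2\pi)^m}\vol\{\xi:\ \xi\cdot y\le\delta(y)\text{ for all }y\}.$$
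\end{lemma}

For the last lemma let $Q$ be a finite convex field. For $s\ge0$ define
$I^s_x(v,y)$ in the same way as $I_x(v,y)$, with $\omega_s$ in place of
$\omega=\omega_0$. By (\ref{e9}),
\begin{equation}\label{e13}
U(x+iy,s)=Q(x)+s+\sinh s\ \min_vI_x^s\Big(v,\frac y{\sinh s}\Big).
\end{equation}

\begin{lemma}\label{l8}
{\rm(i)} For $0\le s\le1$ and $x$ in a compact set,
$I_x^s(v,y)\ge c(|v|+|y|)-C$ with some $c>0$.

{\rm(ii)} For all $x,y$ and $s>0$ we have
$U(x+iy,s)\ge Q(x)+(1-M(x))s$.

{\rm(iii)} The function $M$ is continuous, and $S=\{M\le1\}$.
\end{lemma}

\pf{Lemma \ref{l6}}
Since $\Delta_pF(x)$ is convex, even and non-negative in $p$, its maximum over
$|p|\le t$ is at most $\sum_j\Delta_{\sqrt m\,te_j}F(x)$. So it is enough to
consider $\int_0^b\Delta_{te_j}F(x)\,t^{-2}dt$ with $b=\sqrt m$. On a line
parallel to $e_j$ the second derivative of $F$ is a positive measure. Its mass
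on bounded intervals is bounded, locally uniformly with respect to the line.
Our integral is the convolution of this measure with the kernel
$$\rho\mapsto\int_0^b(t-|\rho|)_+\,t^{-2}dt\le\log^+(b/|\rho|),$$
which belongs to $L^r(\R)$. The lemma follows from Minkowski's inequality and
Fubini's theorem.
\done

\pf{Lemma \ref{l7}}
(i) Let $D(x,\epsilon)$ denote the ball in $\C^m$, and let $L>0$ be a local
Lipschitz constant of $Q$. The psh function $\max\{V,Q(x)-2L\epsilon\}$ agrees
with $V$ in a neighborhood of $S\cap D(x,\epsilon)$. By (\ref{e11}) its
oscillation on $D(x,\epsilon)$ is at most $C\epsilon(1+T_F(x))$. Therefore
$$\epsilon^{-m}\mu(D(x,\epsilon/2))\le C(1+T_F(x))^m.$$
By Lemma \ref{l6} the left hand side is bounded in $L^2_{\rm loc}(\R^m)$ as
$\epsilon\to0$. It converges weakly to a positive multiple of $\mu$. So $\mu$
has a locally square integrable density.

(ii) Homogeneity of $\delta$ is clear from (\ref{e12}). The limit is psh, so
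$\delta$ is convex. The Monge--Amp\`ere measure of the left hand side of
(\ref{e12}) is $A\mapsto\epsilon^{-m}\mu(x+\epsilon A)$, and it converges
weakly to that of the right hand side. For a smooth convex function
$\varphi$ we have
$$(dd^c(p\cdot u+\varphi(y)))^m=\frac{m!}{(2\pi)^m}\det D^2\varphi(y)\,du\,dy.$$
By approximation the same formula holds for $\delta$, with
$\det D^2\varphi\,dy$ replaced by the real Monge--Amp\`ere measure of
$\delta$. This is a point mass at $y=0$ of size $\vol\partial\delta(0)$, and
$\partial\delta(0)$ is the set in the statement. Evaluating the measures on
the unit ball completes the proof.
\done

\pf{Lemma \ref{l8}}
(i) By convexity and (\ref{e2}), the numerator in $I^s_x(v,y)$ is at least
$-2L|v|\omega_s$, and also at least $\alpha(|v|\omega_s+|y|\sin\phi)-C$. Use
the first bound on $[0,\phi_0]$ and the second on $[\phi_0,\pi]$, where
$\phi_0$ is so small that $2L\phi_0<\alpha(\pi-\phi_0)$.

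(ii) Let $b:=\cosh^2(s/2)$. Then
$\omega_s-b\omega_0=(b-1)(1+\cos\phi)\ge0$. The quotient $(Q(x+tv)-Q(x))/t$
increases with $t$. Hence
$$I_x^s(v,y)\ge I_x^s(v,0)\ge I_x(bv,0)/b\ge-M(x)/b.$$
Since $M\ge0$ and $(\sinh s)/b=2\tanh(s/2)\le s$, the claim follows from
(\ref{e13}).

(iii) The integrand of $I^s_x(v,0)$ is bounded when $x,v,s$ are bounded,
because $Q$ is locally Lipschitz. So $I_x^s(v,0)$ is continuous in $(x,v,s)$,
$s\ge0$. Together with (i) this shows that $M$ is continuous. If $M(x)\le1$,
then $V(x)=Q(x)$ by (ii) and Theorem \ref{t2}. If $M(x)>1$, choose $v$ with
$I_x(v,0)<-1$. Then (\ref{e13}) gives $U(x,s)<Q(x)$ for small $s$.
\done

\pf{Theorem \ref{t3}}
We first verify (\ref{e11}) with $F=Q$. Let $z=x+u+iy$ with
$|u|,|y|\le\epsilon$. Take $s=\epsilon$ and $v=0$ in (\ref{e9}), and put
$y':=y/\sinh\epsilon$, so that $|y'|\le1$. Since $Q$ is locally Lipschitz,
$$V(z)\le Q(x)+C\epsilon+\frac{\sinh\epsilon}{2\pi}\int_0^\pi
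\frac{\Delta_{y'\sin\phi}Q(x)}{1-\cos\phi}\,d\phi
\le Q(x)+C\epsilon(1+T_Q(x)).$$
Thus $\mu_Q$ is absolutely continuous.

By Alexandrov's theorem, at almost every point $x$ we have
\begin{equation}\label{e14}
Q(x+p)=Q(x)+\nabla Q(x)\cdot p+O(|p|^2)\qquad\text{for bounded }p.
\end{equation}
Fix such a point with $M(x)<1$, so that $V(x)=Q(x)$. We shall verify
(\ref{e12}). For $w=u+iy$ and $\sigma>0$ put
$$U_\epsilon(w,\sigma):=\frac{U(x+\epsilon w,\epsilon\sigma)-Q(x)}{\epsilon}.$$
The left hand side of (\ref{e12}) is $\inf_\sigma U_\epsilon(w,\sigma)$.

Let $u,y,v$ be bounded and let $\sigma$ stay in a compact subset of
$(0,\infty)$. Then $\omega_{\epsilon\sigma}(\phi)\ge c(\epsilon^2+\phi^2)$. By
(\ref{e14}) the numerator in $I^{\epsilon\sigma}_{x+\epsilon u}(v,y)$ equals
$2\omega_{\epsilon\sigma}\nabla Q(x)\cdot v+O(\epsilon^2+\phi^2)$. So the
integrand is bounded. Dominated convergence, applied along convergent
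sequences of the parameters, shows that
$I^{\epsilon\sigma}_{x+\epsilon u}(v,y)\to I_x(v,y)$ locally uniformly. By
Lemma \ref{l8}(i) the minimizing vectors $v$ remain bounded. With
$J(y):=\min_vI_x(v,y)$, formula (\ref{e13}) now gives
\begin{equation}\label{e15}
U_\epsilon(w,\sigma)\to\nabla Q(x)\cdot u+\sigma\big(1+J(y/\sigma)\big)
\end{equation}
locally uniformly on $\C^d\times(0,\infty)$.

It remains to control large and small $\sigma$. Let $w$ be bounded and
$\epsilon$ small. By Lemma \ref{l8}(ii) and the continuity of $M$,
$$U_\epsilon(w,\sigma)\ge\tfrac12(1-M(x))\sigma-C,$$
whereas $U_\epsilon(w,1)\le C$. So the infimum may be restricted to
$\sigma\le\sigma_1$, with $\sigma_1$ independent of $\epsilon$ and $w$. By
Lemma \ref{l4}, $U_\epsilon(w,\sigma)\ge U_\epsilon(w,\eta)-\eta$ for
$\sigma\le\eta$. So the further restriction $\sigma\ge\eta$ changes the
infimum by at most $\eta$. These estimates hold for the limit in (\ref{e15})
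too. As $\eta>0$ is arbitrary, (\ref{e12}) holds with
$$\delta(y)=\inf_{\sigma>0}\sigma\big(1+J(y/\sigma)\big).$$
We have $\xi\cdot y\le\delta(y)$ for all $y$ if and only if
$\xi\cdot y\le1+J(y)$ for all $y$, that is, if and only if $\HH(x,\xi)\le1$.
By Lemma \ref{l7}, formula (\ref{e5}) holds on $\{M<1\}$. On $\{M>1\}$ both
sides vanish, since $\HH(x,\xi)\ge M(x)$. This proves (\ref{e5}) whenever
$\{M=1\}$ has measure zero.

To remove this restriction, consider the fields $Q/t$, $t>0$. For them $M$ and
$\HH$ are replaced by $M/t$ and $\HH(x,t\xi)/t$. For all but countably many
$t$ the set $\{M=t\}$ has measure zero, and then
$$d\mu_{Q/t}(x)=\frac{d!}{(2\pi t)^d}\vol\{\xi:\HH(x,\xi)\le t\}\,dx.$$
Adding a constant, we may assume that $Q\ge0$. Then (\ref{e3}) shows that
$V_{Q/t}$ lies between $V_Q$ and $V_Q/t$. Hence $\mu_{Q/t}\to\mu_Q$ weakly as
$t\to1$. Letting $t\downarrow1$, we obtain (\ref{e5}) by dominated
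convergence. Letting $t\uparrow1$, we obtain
$\supp\mu_Q\subset\overline{\{M<1\}}$.

If $M(x)<1$, then the bound $I_x(v,y)\ge\max\{-M(x),\,c|y|-C\}$ shows that
$\HH(x,\xi)\le1$ for all small $\xi$. So the density in (\ref{e5}) is positive
on the open set $\{M<1\}$. This proves the formula for the support.

Finally, let $Q$ be even. Choose a measurable
$g(\phi)\in\partial Q(x\cos\phi)$ with $g(\pi-\phi)=-g(\phi)$. Then
$$Q(x+\omega v)\ge Q(x\cos\phi)+\omega\,g(\phi)\cdot(v+x),\qquad
\int_0^\pi g\,d\phi=0.$$
So the supremum defining $M(x)$ is attained at $v=-x$. With $q(t):=Q(tx)$,
integration by parts gives
$$M(x)=\frac1\pi\int_0^\pi\frac{q(1)-q(\cos\phi)}{1-\cos\phi}\,d\phi
=\frac1\pi\int_0^\pi(1+\cos\phi)\,q'(\cos\phi)\,d\phi.$$
As $q'$ is odd, this is (\ref{e6}). It implies that
$M(\lambda x)\le\lambda M(x)$ for $0<\lambda<1$. Hence
$\overline{\{M<1\}}=\{M\le1\}$.
\done

\pf{Theorem \ref{t4}}
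The substitution $t=\tan\theta$ in (\ref{e1}) gives
$$V(x+iy)=\frac1\pi\int_{-\infty}^\infty\frac{Q(x+ty)}{1+t^2}\,dt.$$
In particular $V=Q$ on $\R^m$, and
\begin{equation}\label{e16}
\frac{V(x+\epsilon(u+iy))-Q(x)}{\epsilon}=\frac1\pi\int_0^\infty
\frac{Q(x+\epsilon u+ty)+Q(x+\epsilon u-ty)-2Q(x)}{\epsilon^2+t^2}\,dt.
\end{equation}
The function $Q$ is Lipschitz on $\R^m$, with some constant $L$. Since $e^Q$
is convex, $F:=Q+\frac12L^2|x|^2$ is convex.

Let $x$ be bounded and $|u|,|y|,\epsilon\le1$. For $t\le1$ the numerator in
(\ref{e16}) is at most $2L\epsilon+\Delta_{ty}F(x)$. For $t\ge1$ it is
$O(\log(2+t))$. This gives (\ref{e11}), so $\mu_K$ is absolutely continuous.

Alexandrov's theorem for $F$ shows that (\ref{e14}) holds for almost every
$x$. Fix such an $x$, and let $u,y$ be bounded. For $t\le1$ the numerator in
(\ref{e16}) is $2\epsilon\nabla Q(x)\cdot u+O(\epsilon^2+t^2)$. By dominated
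convergence, (\ref{e12}) holds with $p=\nabla Q(x)$ and $\delta=\delta_x$.
Lemma \ref{l7} now yields the convexity of $\delta_x$ and the formula for
$\mu_K$.

The function $\delta_x$ is even, so it remains to show that $\delta_x(y)>0$
for $y\ne0$. A supporting functional of $K$ gives a real number $a$ such that
$$Q(x+ty)-Q(x)\ge\log|1+at|,\qquad t\in\R.$$
The inequality is strict near $t=-1/a$ if $a\ne0$, and for large $t$ if $a=0$.
Therefore
$$\delta_x(y)>\frac1\pi\int_0^\infty\log|1-a^2t^2|\,\frac{dt}{t^2}=0.$$
So $\delta_x$ is a norm, and the density of $\mu_K$ is positive almost
everywhere.
\done

\end{document}
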